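\documentclass{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dfn}[1]{\emph{#1}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Three-manifolds with a contact sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the curvature of a circle bundle enters the condition for an invariant triple of $1$-forms to be a contact sphere, that is, for all its nonzero linear combinations to be contact forms. We find that the curvature is only bounded on one side, so that contact spheres survive a Dehn surgery along the fibres. As a consequence, we prove that every closed orientable $3$-manifold admits a contact sphere, settling an existence problem that goes back to Geiges and Gonzalo. In fact, all but finitely many homotopy classes of coframes contain one.
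\end{abstract}

\vskip5pt{\small\textbf{MSC classification}: Primary 53D35; Secondary 57R65, 53C15}\vskip0.5pt
\vskip4pt{\small\textbf{Key words}: contact spheres, circle bundles, Dehn surgery}\vskip10pt

\section{Introduction}
A \dfn{contact sphere} on a $3$-manifold is a triple of $1$-forms $(\alpha_1,\alpha_2,\alpha_3)$ such that every nonzero linear combination with constant coefficients is a contact form; a pair with the same property is called a \dfn{contact circle}. Both notions were introduced by Geiges and Gonzalo in~\cite{GG95}. Every closed orientable $3$-manifold has a contact form, by Martinet's theorem (\cite{Martinet}), and Geiges and Gonzalo showed in~\cite{GG97} that it has a contact circle. Since the forms in such a family are pointwise independent, triples are the only case left; here the existence problem has remained open.

The known results on contact spheres are rather restrictive. The taut ones, whose unit combinations all define the same volume form, are related to hyperk\"ahler metrics; among closed manifolds, they exist precisely on the left quotients of $\SU(2)$ (\cite{GG95,GG09}). Non-taut examples were found in~\cite{GG97} on $S^1\times S^2$ and on connected sums of copies of $S^1\times S^2$ and such quotients. Zessin studied invariant contact spheres on principal circle bundles, and proved that the base must be a sphere or a projective plane (\cite{Zessin}). We are not aware of any earlier example on a closed aspherical manifold, not even on the torus $T^3$.

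\smallskip
In this paper we show that there is no topological restriction at all. Every closed oriented $3$-manifold has a contact sphere, inducing any given spin structure; moreover, with finitely many possible exceptions, every homotopy class of coframes contains a contact sphere (see Theorem~\ref{thm:main}). In particular, contact spheres exist on $T^3$ and on all closed orientable hyperbolic $3$-manifolds.

Our problem is related to the method by which Conti and Fern\'andez classified the nilpotent Lie algebras with a calibrated $\Gtwo$-structure (\cite{ContiFernandez}; see also \cite{ApostolovSalamon}). They use two facts about a closed $\Gtwo$ form $\varphi$. One is that $(X\hook\varphi)^3$ is nonzero for every nonzero vector $X$. Contact spheres arise from this very condition: given a triple $\alpha_i$ on $Y$, consider on $Y\times\R\times T^3$ the closed form
\[\varphi=\pm dx^1\wedge dx^2\wedge dx^3+\sum_i dx^i\wedge d(e^s\alpha_i).\]
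If $X=\sum n_i\,\partial/\partial x^i$ is nonzero, then $(X\hook\varphi)^3$ vanishes nowhere if and only if $\sum n_i\alpha_i$ is a contact form. The other fact is that if $\varphi$ is invariant along a circle bundle with connection form $\eta$, then $\varphi=\omega\wedge\eta+\psi^+$, and the curvature $d\eta$ is forced to lie in the kernel of the Lefschetz map of $\omega$.

An invariant triple has a similar decomposition,
\[\alpha=u\,\eta+\beta,\]
where $u$ and $\beta$ are basic and take values in $\R^3$. This time the curvature is constrained by an inequality, which remains true when the curvature is increased (see Proposition~\ref{prop:curvature}). So we can change the circle bundle, keeping $u$ and $\beta$ fixed. If this is done near a single fibre, the effect is a Dehn surgery.

The use of surgery goes back to \cite{Martinet}, and that of invariant forms to \cite{Lutz}; our operation is a version for triples of the contact $(+1)$-surgery of \cite{DingGeiges}. The difficulty is that only one surgery coefficient is available, and only along very special knots. On the standard sphere $S^3$, these include the great circles. We show that a small perturbation of the standard contact sphere allows any link that projects to an arrangement of great circles on $S^2$, with arbitrary crossings (see Lemma~\ref{lemma:realize}).

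It then remains to prove that surgery on these links, with all framings zero, gives every closed oriented $3$-manifold. We deduce this from Kaplan's theorem on even surgery presentations (\cite{Kaplan}) by Kirby calculus.

\section{Contact spheres and circle bundles}
\label{sec:bundles}
In this section we describe invariant contact spheres and introduce the surgery. We begin by fixing some notation.

Let $Y$ be an oriented $3$-manifold. We regard a triple of $1$-forms as a form $\alpha$ with values in $\R^3$, and set $\alpha_n=\langle\alpha,n\rangle$ for $n$ in $\R^3$; the same notation applies to other $\R^3$-valued objects. We say that $\alpha$ is a \dfn{positive} contact sphere if
\begin{equation}
\label{eqn:positive}
\alpha_n\wedge d\alpha_n>0 \quad\text{for all } n\neq0,
\end{equation}
and a \dfn{negative} one if the opposite inequality holds. On a closed manifold, \eqref{eqn:positive} is an open condition in the $C^1$ topology. It implies that $\alpha_n$ has no zeroes, so $\alpha$ is a coframe. Replacing $\alpha$ with $-\alpha$ does not affect \eqref{eqn:positive}, and we shall always assume that this coframe is positively oriented. It then induces a spin structure on $Y$.

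\smallskip
Let $P$ be a principal circle bundle over an oriented surface $S$, with fundamental vector field $\xi$ of period $2\pi$. Let $\eta$ be a connection form, with curvature $F=d\eta$. We identify basic forms with forms on $S$, and orient $P$ by the product of $\eta$ with a positive area form. An invariant triple on $P$ can be written uniquely as
\[\alpha=u\,\eta+\beta,\qquad u=\xi\hook\alpha,\quad \xi\hook\beta=0,\]
where $u$ is a function and $\beta$ a $1$-form on $S$, both with values in $\R^3$.

\begin{proposition}
\label{prop:curvature}
The triple $u\,\eta+\beta$ is a positive contact sphere if and only if
\begin{equation}
\label{eqn:inequality}
u_n^2\,F+u_n\,d\beta_n+\beta_n\wedge du_n>0\quad\text{for all } n\neq 0.
\end{equation}
In this case, if $P'$ is another circle bundle over $S$, with a connection form $\eta'$ of curvature $F'\geq F$, then $u\,\eta'+\beta$ is a positive contact sphere on $P'$.
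\end{proposition}
\begin{proof}
We have $d\alpha_n=du_n\wedge\eta+u_nF+d\beta_n$. Since basic $3$-forms are zero,
\[\alpha_n\wedge d\alpha_n=\eta\wedge\bigl(u_n^2\,F+u_n\,d\beta_n+\beta_n\wedge du_n\bigr).\]
This gives the first statement. The second follows because the coefficient of $F$ is non-negative.
\end{proof}

\begin{remark}
Taking $n$ orthogonal to the value of $u$ at a point, we see from \eqref{eqn:inequality} that $u/|u|\colon S\to S^2$ is a local diffeomorphism. This accounts for Zessin's restriction on the base. For this reason, we shall only require invariance near certain knots, with a different circle action for each knot.
\end{remark}

Consider now a solid torus $U=S^1\times D^2$, with coordinates $t\in\R/2\pi\Z$ and polar coordinates $(r,\vartheta)$, $r\leq1$, oriented by $dt\wedge r\,dr\wedge d\vartheta$. On its boundary, we denote by $l$ and $m$ the curves along which $t$ and $\vartheta$ increase, respectively.

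\begin{lemma}
\label{lemma:surgery}
Let $\alpha$ be a positive contact sphere on $Y$, and let $U\subset Y$ be a solid torus as above on which $\alpha$ is invariant under $\partial/\partial t$. Let $Y'$ be obtained by replacing $U$ with a solid torus whose meridian is $m+l$. Then $Y'$ has a positive contact sphere which coincides with $\alpha$ on $Y\setminus U$.
\end{lemma}
\begin{proof}
On $U$ we can write $\alpha=u\,dt+\beta$, and the connection $dt$ is flat. Choose a non-decreasing function $f(r)$, equal to $0$ near $r=0$ and to $1$ near $r=1$. On a second solid torus $U'$, with coordinates $(t',r,\vartheta)$, the connection form
\[\eta'=dt'+f(r)\,d\vartheta\]
has curvature $f'(r)\,dr\wedge d\vartheta\geq0$. By Proposition~\ref{prop:curvature}, $\alpha'=u\,\eta'+\beta$ is a positive contact sphere on $U'$. Near the boundary, the orientation-preserving map
\[(t',r,\vartheta)\mapsto(t'+\vartheta,r,\vartheta)\]
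pulls $\alpha$ back to $\alpha'$, and it takes the meridian of $U'$ to a curve in the class $m+l$. We use this map to glue in $U'$.
\end{proof}

\section{Circular case}
\label{sec:circular}
In this section we construct contact spheres on the manifolds obtained by surgery on a special class of links in $S^3$.

We identify $S^3$ with the group of unit quaternions, and $\R^3$ with $\operatorname{Im}\HH$. The left-invariant form
\[\alpha^0=-\bar q\,dq\]
satisfies $d\alpha^0_1=2\alpha^0_2\wedge\alpha^0_3$ and the cyclic permutations of this equation. We orient $S^3$ by $\alpha_1^0\wedge\alpha_2^0\wedge\alpha_3^0$, so that $\alpha^0$ is a positive contact sphere.

Every great circle is an orbit of a free circle action
\begin{equation}
\label{eqn:action}
q\mapsto e^{tv}q,\qquad v\in\operatorname{Im}\HH,\quad |v|=1,
\end{equation}
and this action preserves $\alpha^0$. A connection form is given by $\eta=\langle dq\,\bar q,v\rangle$. From
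\[d(dq\,\bar q)=dq\,\bar q\wedge dq\,\bar q,\qquad dq\,\bar q=-q\,\alpha^0\,\bar q,\]
we obtain $\eta\wedge d\eta=-2\,\alpha_1^0\wedge\alpha_2^0\wedge\alpha_3^0<0$. Therefore, any two orbits of \eqref{eqn:action} have linking number $-1$.

Given a positive contact sphere $\alpha$ on $S^3$, we say that a knot $K$ is \dfn{standard} if there are a great circle $C$ and a diffeomorphism $\psi$ of $S^3$ such that $K=\psi(C)$ and $\alpha=\psi_*\alpha^0$ near $K$. Then $K$ has arbitrarily thin tubular neighbourhoods on which $\alpha$ is invariant under a circle action, and the orbits contained in them are again standard.

\begin{lemma}
\label{lemma:standard}
Let $\alpha$ be a positive contact sphere on $S^3$, and $L$ a link whose components are standard. Then the manifold obtained by $0$-surgery on every component of $L$ has a positive contact sphere, which coincides with $\alpha$ outside a tubular neighbourhood of $L$.
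\end{lemma}
\begin{proof}
Choose disjoint invariant neighbourhoods of the components, and apply Lemma~\ref{lemma:surgery} to each of them. The curves $m$ and $l$ have linking numbers $+1$ and $-1$ with the core, respectively. Hence $m+l$ is the Seifert longitude.
\end{proof}

Let $\Sigma$ be the great sphere $S^3\cap\operatorname{Im}\HH$. We represent links by diagrams on $\Sigma$, projecting from the poles $\pm1$; at a crossing, the upper strand is the one with larger real part. We say that a diagram is \dfn{circular} if its components are distinct great circles of $\Sigma$, no three of which have a point in common. No condition is imposed on the choice of the upper strand at each crossing. A link is circular if it is isotopic to one with a circular diagram.

\begin{lemma}
\label{lemma:realize}
For every circular link there is a positive contact sphere $\alpha$ on $S^3$, homotopic to $\alpha^0$ as a coframe, such that the link is isotopic to one whose components are standard for $\alpha$.
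\end{lemma}
\begin{proof}
Let $C_1,\dotsc,C_k$ be the great circles in the diagram. Around each crossing $p$ choose small concentric open balls $B_p\supset B'_p\supset B_p''$ in $S^3$ of decreasing radii, with the $B_p$ pairwise disjoint. Let $\chi_p$ be a function supported in $B_p$ and equal to $1$ on $B'_p$. For each $i$, define a vector field on $S^3$ by
\[Z_i(q)=\sum_{p\in C_i}\pm\chi_p(q)\,\bar p\,q,\]
where the sign is $+$ if $C_i$ is the upper strand at $p$, and $-$ otherwise. Let $\psi_i$ be its flow at a small time $\epsilon>0$, and set
\[K_i=\psi_i(C_i),\qquad \alpha^i=(\psi_i)_*\alpha^0.\]
On a neighbourhood of $\overline{B''_p}$, for $p$ in $C_i$, the map $\psi_i$ is the left translation by $e^{\pm\epsilon\bar p}$. This has two consequences.

First, for $q$ in $\Sigma$ near $p$,
\[\re\psi_i(q)=\pm\langle p,q\rangle\sin\epsilon .\]
So the two knots that pass near $p$ do so on opposite sides of $\Sigma$, in the prescribed order. As $K_i$ is $C^1$-close to $C_i$, the $K_i$ are disjoint and form a link with the given diagram, up to isotopy.

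Secondly, $\alpha^i=\alpha^0$ on $B_p''$, because $\alpha^0$ is left-invariant.

The compact set $C_i\setminus\bigcup_pB_p''$ does not meet the other circles. Hence we can choose a function $\rho_i$, independent of $\epsilon$, which equals $1$ near this set and whose support is disjoint from $C_j$ for $j\neq i$. Set
\[\alpha=\alpha^0+\sum_i\rho_i\,(\alpha^i-\alpha^0).\]
As $\epsilon$ tends to zero, $\alpha$ tends to $\alpha^0$ in the $C^1$ topology. So, for small $\epsilon$, it is a positive contact sphere homotopic to $\alpha^0$. Moreover, for small $\epsilon$ the knot $K_i$ misses the support of $\rho_j$ for $j\neq i$, and each of its points lies either in the interior of $\{\rho_i=1\}$ or in a ball $B_p''$ with $p\in C_i$. In both cases $\alpha=\alpha^i$ near that point. Thus $K_i$ is standard.
\end{proof}

Combining Lemma~\ref{lemma:standard} and Lemma~\ref{lemma:realize}, we obtain:
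\begin{theorem}
\label{thm:circular}
The manifold obtained by $0$-surgery on every component of a circular link has a positive contact sphere.
\end{theorem}

\begin{remark}
Three great circles with alternating crossings form the Borromean rings, and $0$-surgery on this link gives $T^3$. So the torus carries a contact sphere, obtained from a perturbation of $\alpha^0$ by three surgeries.
\end{remark}

\section{General case}
\label{sec:general}
In this section we show that Theorem~\ref{thm:circular} applies to every closed oriented $3$-manifold. We refer to \cite{GompfStipsicz} for Kirby calculus.

Given a framed link $L$ in $S^3$, let $X_L$ be the $4$-manifold obtained by attaching $2$-handles to $B^4$ along $L$, and let $Y_L$ be its boundary. We say that $L$ is \dfn{even} if all the framings are even. In this case $X_L$ has a unique spin structure, which induces one on $Y_L$. We call two even links \dfn{equivalent} if the resulting $3$-manifolds are diffeomorphic as oriented spin manifolds. We shall need the following known facts.
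\begin{enumerate}
\item[(a)] Every closed connected spin $3$-manifold has the form $Y_L$ for some even link $L$ (\cite{Kaplan}; see also \cite[Section 5.7]{GompfStipsicz}).
\item[(b)] If a component $A$ of an even link $L$ has a $0$-framed meridian $D$ in $L$, and $L'$ is obtained by erasing $A$ and $D$, then $X_L\cong X_{L'}\,\#\,(S^2\times S^2)$ (\cite[Section 5.1]{GompfStipsicz}). In particular, $L$ and $L'$ are equivalent.
\end{enumerate}
We also use an elementary property of diagrams. Call an arc in a diagram an \dfn{overarc} if it passes over the rest of the diagram and, when followed in a suitable direction, reaches each of its self-crossings first as the upper strand. Replacing an overarc with another one having the same endpoints does not change the link.

\smallskip
A crossing in a diagram has four corners. By \dfn{smoothing} the crossing at a given corner we mean joining the two half-strands that bound this corner, and also the two half-strands that bound the opposite corner. Suppose that the crossing involves distinct components $A$ and $B$, with framings $a$ and $b$. Then the smoothing merges them into a single component, to which we assign the framing
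\begin{equation}
\label{eqn:framing}
a+b+2\lk(A,B),
\end{equation}
where $A$ and $B$ are oriented compatibly with the smoothing.

\begin{lemma}
\label{lemma:smoothing}
Let $\Lambda$ be an even link with a circular diagram, and let $\Lambda'$ be obtained by smoothing crossings $x_1,\dotsc,x_r$. Assume that the graph whose vertices are the components of $\Lambda$ and whose edges are the $x_j$ has no cycles. Then $\Lambda'$ is equivalent to a circular link, obtained by adding to $\Lambda$ some $0$-framed components.
\end{lemma}
\begin{proof}
For each $j$, take a generic great circle through $x_j$ that does not enter the chosen corner, and displace it slightly so that it cuts a small triangle off this corner. We obtain great circles $D_1,\dotsc,D_r$, and we can assume that the enlarged diagram is circular and that no further strand meets the triangles. Let $D_j$ pass under the two strands at the vertices of its triangle, over $\Lambda$ at every other crossing, and over $D_i$ for $i<j$. Give each $D_j$ the framing $0$.

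Let $A$ and $B$ be the components that cross at $x_r$. Apart from the side of its triangle, $D_r$ is an overarc. So $D_r$ is isotopic to a small circle, bounding a disc that meets $A$ and $B$ once each and misses the other components. Slide $B$ over $A$ along an arc in this disc, in such a way that the new curve misses the disc. Now $D_r$ is a $0$-framed meridian of $A$, and by (b) we can erase both.

The curve that remains is obtained by cutting $A$ and $B$ along the disc and joining the two ends on either side of it. Its framing is \eqref{eqn:framing}, by the formula for a handle slide. On the side that contains $x_r$ it has a curl; removing the curl, we get precisely the smoothing of $x_r$.

The same argument now applies to $D_{r-1},\dotsc,D_1$ in turn. At each step, the two components involved are distinct because the graph has no cycles.
\end{proof}

\begin{lemma}
\label{lemma:universal}
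Every even link is equivalent to a circular link with all framings equal to zero.
\end{lemma}
\begin{proof}
We first show that an even link $L$ is equivalent to a circular even link. Choose a diagram of $L$ consisting of geodesic polygons $P_1,\dotsc,P_k$ in an open hemisphere. Moving the vertices slightly, we can assume that the sides lie on distinct great circles, no three of which are concurrent. Number the sides $e_1,e_2,\dotsc$, listing those of $P_1$ in cyclic order, then those of $P_2$, and so on. Let $C_a$ be the great circle containing $e_a$, and let $c_a$ be the closure of $C_a\setminus e_a$. We turn the $C_a$ into a circular diagram by the following rules:
\begin{itemize}
\item two sides cross as they do in the diagram of $L$;
\item the arcs $c_a$ pass over the sides;
\item $c_b$ passes over $c_a$ when $b>a$.
\end{itemize}
The last rule is also used at the vertices of the polygons.

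Now smooth all the vertices of each $P_i$, at the corner formed by the two sides, except for the vertex $v_i$ between its last and first side. The associated graph is a union of paths, so Lemma~\ref{lemma:smoothing} applies. The smoothed diagram has $k$ components. The $i$-th of them follows $P_i$ outside a neighbourhood of $v_i$, and is completed by an arc $E_i$ that runs through the corresponding arcs $c_a$, in order of decreasing index.

By the rules, $E_k$ is an overarc, so it can be replaced with the short arc of $P_k$ through $v_k$. After this replacement $E_{k-1}$ is an overarc, and so on. Thus the smoothed link is isotopic to $L$. By \eqref{eqn:framing}, its framings can be made to agree with those of $L$ by choosing a suitable even framing on one circle $C_a$ for each polygon, and the framing $0$ on the others. Hence $L$ is equivalent to a circular even link.

\smallskip
It remains to adjust the framings. Let $\Lambda$ be a circular even link, and let $C$ be a component with framing $f$. Add two $0$-framed great circles $A$ and $B$ that pass over $\Lambda$ and form a Hopf link. Smoothing one of their two crossings gives an unknot with one self-crossing and framing $\pm2$; either sign can be obtained, by switching both crossings of $A$ and $B$. This unknot passes over $\Lambda$, so its linking number with $C$ is zero. Next, smooth a crossing of $A$ with $C$. The unknot becomes an overarc, and we recover $\Lambda$, with the framing of $C$ changed to $f\pm2$.

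By Lemma~\ref{lemma:smoothing}, we can therefore change the framing of any component by $2$ in either direction, provided we add some $0$-framed components; the link stays circular and in the same equivalence class. After finitely many steps all the framings are zero.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $Y$ be a closed connected oriented $3$-manifold. Then every spin structure on $Y$ is induced by a positive contact sphere, which can be chosen so that its contact structures are overtwisted. Moreover, all but finitely many homotopy classes of oriented coframes on $Y$ contain a contact sphere.
\end{theorem}
\begin{proof}
Fix a spin structure. By (a) and Lemma~\ref{lemma:universal}, $Y=Y_L$ as a spin manifold, where $L$ is circular and all its framings are zero. Theorem~\ref{thm:circular} gives a positive contact sphere on $Y$. On the complement of a neighbourhood of $L$, its spin structure and the given one are both restrictions of the spin structure of $S^3$. The restriction map from $H^1(Y;\Z_2)$ to the cohomology of this complement is injective, so the two spin structures coincide.

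Now let $j\geq0$, and add to the diagram of $L$ another $j$ great circles, each passing over all the previous ones. They represent split unknots. Apply Lemma~\ref{lemma:realize} to the enlarged link, and replace each of the new components with two orbits in an invariant neighbourhood. We obtain a link $L_j$ with standard components, which is the split union of $L$ and $j$ Hopf links. With all framings zero, (b) gives
\[X_{L_j}\cong X_L\,\#\,j\,(S^2\times S^2).\]
Hence Lemma~\ref{lemma:standard} produces a positive contact sphere $\alpha^{(j)}$ on $Y$, inducing the same spin structure.

The remaining statements follow from a study of the $\alpha^{(j)}$, which we carry out in the Appendix. By Lemma~\ref{lemma:overtwisted}, the contact structures of $\alpha^{(j)}$ are overtwisted for $j\geq1$. The homotopy classes of oriented coframes with a given spin structure are classified by an integer $h$, which ranges over a coset of $4\Z$. Since $X_{L_j}$ and $X_L$ have the same signature, Lemma~\ref{lemma:defect} gives
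\[h(\alpha^{(j)})=h(\alpha^{(0)})+2cj,\]
where $c=\pm2$ does not depend on $Y$. So the positive contact spheres fill a half-line in this coset.

Apply the same construction to $Y$ with the opposite orientation and the corresponding spin structure, and change the sign of the resulting coframes. This gives negative contact spheres on $Y$, and it changes the sign of $h$; thus they fill a half-line in the opposite direction. Only finitely many values of $h$ are left, and $Y$ has finitely many spin structures.
\end{proof}

\begin{remark}
The forms $\omega_i=d(e^s\alpha_i)$ on $Y\times\R$ satisfy $\omega_n\wedge\omega_n=2e^{2s}\,ds\wedge\alpha_n\wedge d\alpha_n$. So a contact sphere determines a hypersymplectic structure in the sense of \cite{Donaldson}, which is rescaled by translations in $s$. By Theorem~\ref{thm:main}, every closed orientable $3$-manifold is the link of a hypersymplectic cone.
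\end{remark}

\begin{remark}
We do not know whether the finitely many exceptions allowed by Theorem~\ref{thm:main} really occur, or whether every homotopy class contains a \emph{positive} contact sphere. Nor does our construction decide which tight contact structures belong to a contact sphere.
\end{remark}

\section*{Appendix}
Here we prove the two lemmas on the contact spheres $\alpha^{(j)}$ that were used in Theorem~\ref{thm:main}. Both rely on the following model.

Apply Lemma~\ref{lemma:surgery} to $(S^3,\alpha^0)$ along two orbits of the action \eqref{eqn:action}. The construction is equivariant, so the result is a circle bundle $P$ over $S^2$ with an invariant contact sphere. The total curvature is initially $-2\pi$, and each surgery increases it by $2\pi$. Hence $P$ is a $3$-sphere in which any two fibres have linking number $+1$. As an oriented circle bundle, it is isomorphic to $S^3$ with an action by right multiplication.

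\begin{lemma}
\label{lemma:overtwisted}
For $j\geq1$, the contact structures $\ker\alpha^{(j)}_n$ are overtwisted.
\end{lemma}
\begin{proof}
Consider one of the split Hopf links in $L_j$, and let $K$ be a third orbit in the same invariant neighbourhood, away from the two surgeries. The function $u$ is constant on $K$; if $n\neq0$ is orthogonal to its value, then $K$ is Legendrian for $\alpha^{(j)}_n$. By invariance, the contact framing of $K$ is the one given by the nearby orbits.

The Hopf link determines a connected summand $P\cong S^3$ of $Y$, in which $K$ is a fibre. So $K$ is an unknot with Thurston--Bennequin invariant $+1$. In a tight contact manifold this invariant is at most $-1$ for every Legendrian unknot (\cite{Eliashberg}); thus $\ker\alpha_n^{(j)}$ is overtwisted. The contact structures given by other values of $n$ are isotopic to it, by Gray stability.
\end{proof}

We now recall from \cite{KirbyMelvin} the \dfn{Hirzebruch defect} of an oriented coframe $\alpha$ on a closed oriented $3$-manifold $Y$. It is defined by
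\[h(\alpha)=p_1(X,\alpha)-3\sigma(X),\]
where $X$ is any compact oriented $4$-manifold with boundary $Y$, $\sigma(X)$ is its signature, and $p_1(X,\alpha)$ is the Pontryagin number relative to the trivialization given by $\alpha$ and the outward normal. If $Y$ is connected, $h$ is a bijection from the set of homotopy classes of oriented coframes inducing a fixed spin structure onto a coset of $4\Z$ in $\Z$. Reversing the orientation of $Y$ and replacing $\alpha$ with $-\alpha$ changes the sign of $h$. On $S^3$, the left-invariant and right-invariant oriented coframes have opposite defects, equal to $\pm2$.

\begin{lemma}
\label{lemma:defect}
Set $c=-h(\alpha^0)=\pm2$. Let $\alpha$ be a positive contact sphere on $S^3$, homotopic to $\alpha^0$ as a coframe, and let $L$ be a $0$-framed link with $k$ standard components. Then the contact sphere $\alpha'$ on $Y_L$ given by Lemma~\ref{lemma:standard} satisfies
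\[h(\alpha')=c\,(k-1)-3\sigma(X_L).\]
\end{lemma}
\begin{proof}
Let $U_1,\dotsc,U_k$ be the solid tori used in the surgeries, and $E$ the closure of their complement. Write $X_L$ as the union of $B^4$, $E\times[0,1]$ and pieces $W_1,\dotsc,W_k$, where $W_i$ consists of $U_i\times[0,1]$ and the corresponding $2$-handle. Since $\alpha'=\alpha$ on $E$, the tangent bundle of $E\times[0,1]$ has a product trivialization compatible with both coframes. Together with $\alpha$ and $\alpha'$, it trivializes $TW_i$ along the whole boundary of $W_i$. Therefore $p_1(X_L,\alpha')$ is the sum of $p_1(B^4,\alpha)=-c$ and the relative Pontryagin numbers of the $W_i$.

The number associated to $W_i$ only depends on the restriction of $\alpha$ to $U_i$ and on the circle action. These are copies of the data on an invariant tube around a great circle in $(S^3,\alpha^0)$. Such tubes form a connected family, so the number is a universal constant $c'$, and
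\[h(\alpha')=-c+c'k-3\sigma(X_L).\]

To determine $c'$, consider the model $P$, for which $k=2$ and the signature is zero. Two invariant oriented coframes on $P$ differ by a map from $S^2$ to $\GL^+(3,\R)$, and every such map is null-homotopic. So, under the identification of $P$ with $S^3$ described above, $\alpha'$ is homotopic to a right-invariant oriented coframe, whose defect is $-h(\alpha^0)=c$. It follows that $-c+2c'=c$, that is, $c'=c$.
\end{proof}

\end{document}
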